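\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{fact}[theo]{Fact}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ques}{Question}
\def\q{\hspace*{\fill}$\Box$\medskip}

\begin{document}
\title{The Tur\'an densities of single 3-graphs jump at $2/9$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Pi_1^{(r)}$ be the set of Tur\'an densities of single $r$-uniform graphs. Erd\H{o}s showed that no Tur\'an density lies strictly between $0$ and $r!/r^r$, and conjectured that a second gap begins at $r!/r^r$. His conjecture, which allows arbitrary forbidden families, was recently disproved by Gu for $r\ge5$ and is open for $r=3$. We prove the case $r=3$ for a single forbidden hypergraph: there is $c>0$ such that no $3$-graph has Tur\'an density in $(2/9,2/9+c)$. In fact, $\Pi_1^{(3)}$ has only finitely many elements below $(189+15\sqrt5)/961=0.23157\ldots$. This constant is within $0.0005$ of the best possible, since we also show that $\Pi_1^{(3)}$ accumulates at $\sqrt3-\frac32=0.23205\ldots$. In contrast, for all large $r$ the conjecture fails even for single $r$-graphs.
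\end{abstract}

\section{Introduction}
An {\em $r$-graph} $G$ has a finite nonempty vertex set $V(G)$ and a set $E(G)$ of $r$-element subsets of $V(G)$, called edges. We abbreviate $\{a,b,c\}$ to $abc$ and $\{1,\ldots,n\}$ to $[n]$. A pair of distinct vertices is {\em covered} if it lies in an edge, and $G$ {\em covers pairs} if this holds for all pairs. In a $3$-graph, the {\em link} of $v$ is the graph of pairs $pq$ with $vpq\in E(G)$. We put $N(u,v)=\{w:uvw\in E(G)\}$, so that $N(u,u)=\emptyset$.

A {\em homomorphism} from $F$ to $G$ is a map $V(F)\to V(G)$ taking every edge onto an edge. We write $F\to G$ if one exists, or equivalently if $F$ is contained in a blow-up of $G$. The {\em product} $H_1\times\cdots\times H_k$ of $r$-graphs has vertex set $V(H_1)\times\cdots\times V(H_k)$, and an $r$-set is an edge if all its $k$ projections are edges. Thus $F$ maps to a product exactly when it maps to every factor.

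Forbidden $r$-graphs are always assumed to have an edge. For a family $\mathcal F$ of $r$-graphs, let $ex(n,\mathcal F)$ be the largest size of an $r$-graph on $n$ vertices containing no member of $\mathcal F$. The {\em Tur\'an density} is $\pi(\mathcal F)=\lim_{n\to\infty}ex(n,\mathcal F)/\binom nr$. Denote
$$\Pi_\infty^{(r)}=\{\pi(\mathcal F):\mathcal F\text{ is a family of $r$-graphs}\},\qquad
\Pi_1^{(r)}=\{\pi(F):F\text{ is an $r$-graph}\}.$$
A number $\alpha\in[0,1)$ is a {\em jump} for $r$-graphs if $\Pi_\infty^{(r)}\cap(\alpha,\alpha+c)=\emptyset$ for some $c>0$.

For $r=2$ every $\alpha$ is a jump, by the Erd\H{o}s--Stone--Simonovits theorem. Erd\H{o}s \cite{E64} proved that $\Pi_\infty^{(r)}\cap(0,r!/r^r)=\emptyset$, and Frankl and R\"odl \cite{FR} found non-jumps for every $r\ge3$. Erd\H{o}s offered \$500 for deciding whether $r!/r^r$ itself is a jump (see \cite{CG,GS}). Gu \cite{Gu} recently showed that it is not when $r\ge5$. For $r=3$, where the number in question is $2/9$, the problem is open. Baber and Talbot \cite{BT1} proved with flag algebras that all numbers in $[0.2299,0.2315]$ are jumps for $3$-graphs, and Liu and Mubayi \cite{LM} proved that $4/9$ is not.

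Less is known about single hypergraphs. Answering a question from \cite{BT2}, Yan and Peng \cite{YP} showed that $\Pi_1^{(3)}$ contains the irrational number $\sqrt3/3$. Conlon and Sch\"ulke \cite{CS} showed that $\Pi_1^{(3)}$ accumulates at $1/2$, and Ai, Ding, Liu and Yang \cite{ADLY} found in it algebraic numbers of arbitrarily large degree. Li and Liu \cite{LL1} found a rational number $\tau$ for which it is undecidable whether a given $3$-graph $F$ has $\pi(F)\le\tau$. These results construct elements of $\Pi_1^{(3)}$. Our main result excludes values, and it relies on the Lagrangian method.

\begin{defi}
For an $r$-graph $G$ and a vector $x$ indexed by $V(G)$, put
$$\lambda(G,x)=\sum_{e\in E(G)}\prod_{v\in e}x_v.$$
Call $x$ {\em feasible} if its entries are nonnegative and sum to $1$. The {\em Lagrangian} $\lambda(G)$ is the maximum of $\lambda(G,x)$ over feasible $x$, and a feasible vector attaining it is {\em optimum}.
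\end{defi}

The next statement is a standard consequence of supersaturation.

\begin{prop}[{see \cite[Sections 2 and 3]{K}}]\label{hom}
For every $r$-graph $F$,
$$\pi(F)=\sup\{r!\lambda(G):F\not\to G\}.$$
In particular, $F\to G$ whenever $r!\lambda(G)>\pi(F)$.
\end{prop}

Throughout the paper,
$$\beta=\frac{189+15\sqrt5}{961}=0.23157\ldots.$$

\begin{theo}\label{main}
There is an integer $n_0$ such that, for every $3$-graph $F$ with $\pi(F)<\beta$, some $3$-graph $G$ on at most $n_0$ vertices satisfies $F\not\to G$ and $\pi(F)=6\lambda(G)$.

Consequently, $\Pi_1^{(3)}\cap[0,\beta)$ is finite, and there is $c>0$ such that no $3$-graph has Tur\'an density in $(\frac29,\frac29+c)$.
\end{theo}

This settles the problem of Erd\H{o}s at $2/9$ for one forbidden hypergraph. We do not settle it for arbitrary families.

By \cite{E64}, a $3$-graph has Tur\'an density $0$ exactly when it maps to an edge. Theorem \ref{main} gives a criterion of the same kind at $2/9$, and at every other level below $\beta$.

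\begin{coro}\label{univ}
For every $\alpha\in[0,\beta)$ there is a $3$-graph $U_\alpha$ such that a $3$-graph $F$ has $\pi(F)\le\alpha$ if and only if $F\to U_\alpha$.
\end{coro}

So the undecidability found in \cite{LL1} cannot occur below $\beta$. Our second theorem shows that the finiteness in Theorem \ref{main} ends soon after $\beta$.

\begin{theo}\label{acc}
$\Pi_1^{(3)}$ contains a strictly increasing sequence which begins with $0,\frac29,\beta$ and converges to $\sqrt3-\frac32=0.23205\ldots$.
\end{theo}

Hence the smallest accumulation point of $\Pi_1^{(3)}$ lies in $[\beta,\sqrt3-\frac32]$. One might suspect that single hypergraphs jump at $r!/r^r$ for every $r$. Our third theorem rules this out, strengthening Gu's theorem for large $r$.

\begin{theo}\label{large}
For every $r\ge5000$ and $c>0$ there is an $r$-graph $F$ with $r!/r^r<\pi(F)<r!/r^r+c$.
\end{theo}

The closest work in method is that of Li and Liu \cite[Section 3]{LL2} on uniform Tur\'an densities. They use the ladders defined below. Following Schoenberg, they also represent the Hessian at an optimum vector by squared distances, as in Fact \ref{metric}, and Lemma \ref{light} is a quantitative relative of one of their steps. Their compactness theorem shows that, in the absence of long ladders, a limit of Lagrangians is attained by a finite structure. It does not exclude convergence from above, which is the issue in the jump problem.

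Section \ref{sketch} reduces Theorem \ref{main} and Corollary \ref{univ} to three lemmas. Sections \ref{secacc} and \ref{seclarge} prove Theorems \ref{acc} and \ref{large}. Section \ref{prelim} collects properties of optimum vectors, and Section \ref{proofs} proves the three lemmas.

\section{Sketch of the proof of Theorem \ref{main}}\label{sketch}
Three small $3$-graphs play a special role.

\medskip
$\mathbf{K_4^-}$: the $3$-graph on $\{0,1,2,3\}$ with edges $012,013,023$. Weight $\frac13$ on $0$ and $\frac29$ on the other vertices gives $6\lambda(K_4^-)\ge\frac8{27}>\beta$.

$\mathbf{F_{3,2}}$: the $3$-graph on $[5]$ with edges $123,145,245,345$. Let $z=\frac{18-3\sqrt5}{31}$. Weight $\frac z3$ on $1,2,3$ and $\frac{1-z}2$ on $4,5$ gives $6\lambda(F_{3,2})\ge\frac32z(1-z)^2+\frac29z^3=\beta$.

$\mathbf{D}$: the $3$-graph on $\{1,\ldots,5,1',\ldots,5'\}$ which has the three edges $i'jk$, $ij'k$, $ijk'$ for each edge $ijk$ of $F_{3,2}$.

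\begin{fact}\label{toD}
If $\pi(F)<\beta$, then $F\to D$.
\end{fact}
{\em Proof of Fact \ref{toD}.} Proposition \ref{hom} gives homomorphisms $\varphi:F\to K_4^-$ and $\psi:F\to F_{3,2}$. Each edge of $F$ has exactly one vertex in $\varphi^{-1}(0)$. Send $v$ to $\psi(v)'$ if $\varphi(v)=0$, and to $\psi(v)$ otherwise. \q

We say that a vertex $p$ {\em sees} a set $Y$ if $Y\subseteq N(p,s)$ for some vertex $s$.

\begin{fact}\label{fromD}
Let $Y$ be a set of three vertices of a $3$-graph $G$, and suppose that $p$ and $q$ both see $Y$. If each pair in $Y$ forms an edge with some vertex of $N(p,q)$, then $D\to G$.
\end{fact}
{\em Proof of Fact \ref{fromD}.} Write $Y=\{y_1,y_2,y_3\}\subseteq N(p,s)\cap N(q,t)$. Send $1,2,3,4,5,4',5'$ to $y_1,y_2,y_3,p,q,t,s$. For $\{i,j,k\}=[3]$, send $i'$ to a vertex of $N(y_j,y_k)\cap N(p,q)$. \q

An $r$-graph with at least one edge is {\em dense} if all its proper subgraphs have smaller Lagrangian. Every $r$-graph with an edge has a dense subgraph with the same Lagrangian. As in \cite{LL2}, an {\em $\ell$-ladder} in a $3$-graph consists of vertices $b_1,\ldots,b_\ell$ and $a_1,\ldots,a_{\ell-1}$ such that
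$$a_ib_ib_j\text{ is an edge whenever }1\le i<j\le\ell.$$
The $a_i$ need not be distinct from each other or from earlier $b_h$. From now on, $\ell=10^{18}$.

\begin{lemma}\label{ladder}
Let $G$ be a dense $3$-graph with $D\not\to G$. Then $G$ contains no $\ell$-ladder.
\end{lemma}

\begin{lemma}\label{light}
For every $\eta\in(0,1)$ there is $\theta(\eta)\in(0,1)$ with the following property. Let $G$ be a dense $3$-graph with no $\ell$-ladder, and let $x$ be an optimum vector. Then the vertices of weight less than $\theta(\eta)$ have total weight less than $\eta$.
\end{lemma}

\begin{lemma}\label{bounded}
There is an integer $n_0$ such that every dense $3$-graph $G$ with $D\not\to G$ has at most $n_0$ vertices.
\end{lemma}

The first two lemmas serve to prove the third, which yields our main results.

\medskip
{\em Proof of Theorem \ref{main}.} If $\pi(F)=0$, take $G$ to be one vertex. Let $0<\pi(F)<\beta$. Then $\pi(F)$ is the supremum of $6\lambda(G)$ over dense $G$ with $F\not\to G$. By Fact \ref{toD}, each such $G$ has $D\not\to G$, so it has at most $n_0$ vertices by Lemma \ref{bounded}. The supremum is therefore a maximum over $3$-graphs on at most $n_0$ vertices. \q

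{\em Proof of Corollary \ref{univ}.} Let $U_\alpha$ be the product of $D$ and all $3$-graphs $H$, up to isomorphism, with at most $n_0$ vertices and $6\lambda(H)>\alpha$. If $\pi(F)\le\alpha$, then $F\to U_\alpha$ by Fact \ref{toD} and Proposition \ref{hom}. Conversely, let $F\to U_\alpha$, and let $G$ be dense with $F\not\to G$. Then $D\not\to G$, so $|V(G)|\le n_0$. Since $G$ is not one of the factors, $6\lambda(G)\le\alpha$. Hence $\pi(F)\le\alpha$. \q

\section{The proof of Theorem \ref{acc}}\label{secacc}
For a $3$-graph $G$, form $G^+$ by adding two vertices $u,w$ and the edges $uwv$ for all $v\in V(G)$. Giving total weight $z$ to $V(G)$, we see that $6\lambda(G^+)=f(6\lambda(G))$, where
$$f(\alpha)=\max_{0\le z\le1}\Big(\frac32z(1-z)^2+\alpha z^3\Big).$$
The function $f$ is continuous and nondecreasing, and $f(\alpha)\ge\alpha$. We realize it by an operation on forbidden $3$-graphs. This is in the spirit of the transfer functions of \cite{ADLY}, although both the function and the operation are different.

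A vertex $v$ of a $3$-graph has {\em type A} if there are vertices $p,q,s,t,t'$, not necessarily all distinct, such that $vpq$, $vst$, $vst'$ are edges and $ps$, $qs$, $pt$, $qt'$ are covered pairs. It has {\em type B} if there are vertices $v',v''$ such that each of $vv'$, $vv''$, $v'v''$ forms an edge with a vertex of type A.

\begin{claim}\label{types}
(i) In $K_4^-$, the vertex $0$ has type A and the others have type B.

(ii) Suppose that $H$ covers pairs and that each vertex of an edge $e$ has two disjoint edges in its link. Then the vertices of $e$ have both types.

(iii) In $G^+$, the vertices $u$ and $w$ have neither type.
\end{claim}
{\em Proof of Claim \ref{types}.} For (i), take $p=t'=1$, $q=t=2$ and $s=3$. For (ii), let $pq$ and $st$ be the disjoint edges and take $t'=t$. This gives type A, and the edge $e$ itself then gives type B.

For (iii), note that every edge containing $u$ contains $w$. If $u$ had type A, then $w\in\{p,q\}$, and either $w=s$ or $w=t=t'$. One of the four covered pairs would then have equal ends. So $u$, and likewise $w$, does not have type A. If $u$ had type B, it would follow that $v'=w=v''$, which is impossible. \q

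\begin{lemma}\label{transfer}
Let $F$ be a $3$-graph without isolated vertices such that $F\to K_4^-$. There is a $3$-graph $F^*$ with the same two properties and $\pi(F^*)=f(\pi(F))$.
\end{lemma}
{\em Proof of Lemma \ref{transfer}.} Fix $\varphi:F\to K_4^-$. At each vertex of $\varphi^{-1}(0)$ attach the configuration defining type A. At each other vertex of $F$ attach the configuration defining type B, including its three configurations of type A. All auxiliary vertices, including the third vertices of the edges which cover pairs, are new and distinct. Call the result $F^*$. Then $F^*\to H$ exactly when some homomorphism $F\to H$ sends $\varphi^{-1}(0)$ to vertices of type A and all other vertices to vertices of type B. In particular, $F^*\to K_4^-$ by Claim \ref{types}(i).

If $F\not\to G$, then $F^*\not\to G^+$ by Claim \ref{types}(iii). Hence $\pi(F^*)\ge f(\pi(F))$.

For the other direction, let $H$ be dense with $F^*\not\to H$. Then $H$ covers pairs (Fact \ref{basic}) and contains no $K_4^-$, so its links are triangle-free.

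{\em Case 1.} Every link has two disjoint edges.

All vertices have both types, so $F\not\to H$. Thus $6\lambda(H)\le\pi(F)\le f(\pi(F))$.

{\em Case 2.} The link of some vertex $u$ has no two disjoint edges.

This link is a star, say with center $w$. As $H$ covers pairs, $uwv$ is an edge for every other vertex $v$. An edge $wvv'$ avoiding $u$ would create a $K_4^-$. So $H=G^+$, where $G=H-\{u,w\}$. By Claim \ref{types}(ii), every vertex in an edge of $G$ has both types in $H$. Therefore $F\not\to G$, and $6\lambda(H)=f(6\lambda(G))\le f(\pi(F))$. \q

{\em Proof of Theorem \ref{acc}.} Let $\alpha_0=0$ and $\alpha_{k+1}=f(\alpha_k)$. Starting from one edge, Lemma \ref{transfer} shows that every $\alpha_k$ is in $\Pi_1^{(3)}$. Differentiation gives $\alpha_1=\frac29$ and $\alpha_2=\beta$. Write
$$\frac32z(1-z)^2+\alpha z^3=(1-z^3)g(z)+z^3\alpha,\qquad g(z)=\frac{3z(1-z)}{2(1+z+z^2)}.$$
On $[0,1]$ the maximum of $g$ is $\tau=\sqrt3-\frac32$, attained only at $z_0=\frac{\sqrt3-1}2$. For $\alpha<\tau$ it follows that $0<\tau-f(\alpha)\le z_0^3(\tau-\alpha)$. So $\alpha_k$ increases strictly to $\tau$. \q

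\section{The proof of Theorem \ref{large}}\label{seclarge}
We first construct hypergraphs whose Lagrangians are slightly larger than that of an edge. Their existence is due to Gu \cite{Gu}. The strategy of using auxiliary $3$-graphs to control the weights, with an extra term to produce the gain, is also not new: see \cite{Gu} and the account in \cite[Section 1]{LL2} of work by Li, Liu and Mubayi. We give a version for which Lemma \ref{mult} can be proved, and that lemma lets us pass to one forbidden hypergraph. Products are used for a similar passage in \cite{XY}.

Let $n\ge3$. Take vertices $v_i$ for $i\in\mathbb Z_{3n}$ and $o_j$ for $j\in\mathbb Z_3$, and let $V_j=\{v_i:i\equiv j\pmod 3\}\cup\{o_j\}$. For $c\in V_j$ define a partition $(A_c,B_c)$ of $V_{j+1}\cup V_{j+2}$. If $c=o_j$, it is $(V_{j+1},V_{j+2})$. If $c=v_i$, it is obtained from $(V_{j+1},V_{j+2})$ by exchanging $v_{i+1}$ and $v_{i+2}$.

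\medskip
$\mathbf{L_j}$: the $3$-graph with edges $cpq$, where $c\in V_j$, $p\in A_c$ and $q\in B_c$.

$\mathbf{G_n}$: the $16$-graph on $V_0\cup V_1\cup V_2\cup\{z_1,\ldots,z_{12},s_1,\ldots,s_8\}$ with the {\em ordinary} edges $\{z_1,\ldots,z_{12},s_h\}\cup e$, where $h\in[8]$ and $e\in E(L_{h\bmod3})$, and one {\em special} edge $\{s_1,\ldots,s_8,v_1,\ldots,v_8\}$.

\begin{lemma}\label{Gn}
$1<16^{16}\lambda(G_n)\le1+n^{-4}$.
\end{lemma}
{\em Proof of Lemma \ref{Gn}.} We use nonnegative vectors $x$ of total weight $16$, so that the maximum of $\lambda(G_n,x)$ is $P=16^{16}\lambda(G_n)$. Give weight $1$ to each $z_h$, weight $\frac18$ to each $s_h$ and weight $\frac1n$ to each $v_i$. The ordinary edges contribute $1$ and the special edge contributes a positive amount. So $P>1$.

Now let $x$ attain $P$. Let $w_i$ be the weight of $v_i$, let $X_j$ be the weight of $V_j$, and let $s$ be the total weight of the $s_h$. Put $X=X_0+X_1+X_2$ and $\Delta_j=(X_{j+1}-X_{j+2})/2$. Put $\delta_{v_i}=w_{i+1}-w_{i+2}$ and $\delta_{o_j}=0$. Then
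\begin{align}
\lambda(L_j,x)&=\sum_{c\in V_j}x_c(X_{j+1}-\delta_c)(X_{j+2}+\delta_c)\notag\\
&=\frac{X^3}{27}-\frac14\Big(X_j-\frac X3\Big)^2\Big(\frac{4X}3-X_j\Big)-\sum_{c\in V_j}x_c(\delta_c-\Delta_j)^2.\label{defect}
\end{align}
By (\ref{defect}) and the AM--GM inequality, the ordinary edges contribute at most $1$. So does the special edge. Thus the special edge contributes $gP$ for some $g\in(0,1)$.

By Fact \ref{basic}, the partial derivative at each vertex of positive weight is $P$. So the edges containing a vertex $v$ contribute $x_vP$ in total. It follows that each $z_h$ has weight $1-g$, that $s=1+7g$, and that $X=3+5g$. The ordinary edges contribute $(1-g)P$, whence
$$1<P\le(1-g)^{11}(1+7g)(1+5g/3)^3.$$
The right side is log-concave in $g$, equals $1$ at $g=0$, and is less than $0.98$ at $g=\frac1{20}$. Therefore $g<\frac1{20}$, $s<1.4$ and $3<X<3.25$.

Let $\omega=\max_i\min\{w_i,w_{i+1}\}$ and $\varepsilon=5^{-7}\omega^4$. Then $0<\omega<2$ and $\varepsilon<10^{-3}$. Grouping $w_1,\ldots,w_8$ into four consecutive pairs gives $w_1\cdots w_8\le\omega^4(X/4)^4\le\omega^4$. Hence
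$$gP/x_{s_h}\le(s/7)^7\omega^4\le\varepsilon\qquad\text{for every }h\in[8].$$
This gives $8g\le s\varepsilon$, so $X\le3+\varepsilon$ and $X^3/27\le1+2\varepsilon$. The partial derivative at $s_h$ is $P=(1-g)^{12}\lambda(L_{h\bmod3},x)+gP/x_{s_h}$. Thus, for each $j$,
\begin{equation}\label{Pbound}
1<P\le\lambda(L_j,x)+\varepsilon\le1+3\varepsilon.
\end{equation}
So each of the two terms subtracted in (\ref{defect}) is at most $3\varepsilon$. The first gives $(X_j-X/3)^2\le12\varepsilon$ for all $j$, and hence $\Delta_j^2\le12\varepsilon$. The second then gives
$$\sum_iw_i(w_{i+1}-w_{i+2})^2\le2\cdot9\varepsilon+2\cdot12\varepsilon X\le100\varepsilon.$$

Shift the indices so that $w_0,w_1\ge\omega$. Suppose that some $w_t$ is less than $\omega/2$, and take the least such $t\ge2$. Then $t\le2X/\omega<7/\omega$. By the Cauchy--Schwarz inequality,
$$\frac{\omega^2}4<(w_1-w_t)^2\le\sum_{i=0}^{t-2}\frac1{w_i}\cdot\sum_{i=0}^{t-2}w_i(w_{i+1}-w_{i+2})^2\le\frac{14}{\omega^2}\cdot100\varepsilon.$$
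This says that $5^7<5600$, which is false. So all $3n$ weights $w_i$ are at least $\omega/2$. Then $\omega\le3/n$, and (\ref{Pbound}) gives $P\le1+n^{-4}$. \q

Let $G_n^r$ be the $r$-graph obtained by adding the same $r-16$ new vertices, called {\em apexes}, to every edge of $G_n$. By the AM--GM inequality, $r^r\lambda(G_n^r)=16^{16}\lambda(G_n)$.

\begin{theo}[Greenwell and Lov\'asz \cite{GL}; see also \cite{ADFS}]\label{dictator}
Let $r\ge3$. Suppose that $A\subseteq[r]^k$ has size $r^{k-1}$ and any two of its members agree in some coordinate. Then $A=\{u:u_i=c\}$ for some $i\in[k]$ and $c\in[r]$.
\end{theo}

This applies to any set which meets every edge of a product of $k$ single edges exactly once. Indeed, such a set has size $r^{k-1}$ by averaging, and two vectors differing in every coordinate lie in a common edge. Below, a connected $r$-graph is understood to have an edge.

\begin{lemma}\label{mult}
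Let $r\ge5000$, and let $H_1,\ldots,H_k$ be connected $r$-graphs. If $H_1\times\cdots\times H_k\to G_n^r$, then $H_i\to G_n^r$ for some $i$.
\end{lemma}
{\em Proof of Lemma \ref{mult}.} Assume $k\ge2$. Let $\Phi$ be the homomorphism, and let $A$ be the preimage of a fixed apex. Call $e_1\times\cdots\times e_k$ a {\em cell} if $e_j\in E(H_j)$ for all $j$. By Theorem \ref{dictator}, within each cell $A$ is defined by fixing one coordinate $i$.

Consider two cells which differ only in the $j$th edge, where their $j$th edges share a vertex $v$. On the common face $\{u:u_j=v\}$, membership in $A$ is constant if $i=j$. Otherwise it depends on the $i$th coordinate and on no other. So the face determines $i$, and the two cells have the same $i$. By connectivity all cells have the same $i$, say $i=1$.

For $j\ge2$ fix an edge $\{y_{j,1},\ldots,y_{j,r}\}$ of $H_j$, and put $\varphi(v,h)=\Phi(v,y_{2,h},\ldots,y_{k,h})$ for $v\in V(H_1)$ and $h\in[r]$. Then
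\begin{equation}\label{bij}
\{\varphi(v,\sigma(v)):v\in e\}\in E(G_n^r)
\end{equation}
for every $e\in E(H_1)$ and every bijection $\sigma:e\to[r]$. In $e\times[r]$ the preimage of the fixed apex is a row $\{v\}\times[r]$. The preimage of any other apex is a row or a column by Theorem \ref{dictator}, and it is a row by disjointness. So on $r-16$ rows $\varphi$ is constantly equal to an apex, and on the remaining $16$ rows it avoids the apexes.

Define $\psi:V(H_1)\to V(G_n^r)$ as follows. If $\varphi(v,\cdot)$ takes some value at least $16$ times, let $\psi(v)$ be such a value. Otherwise call $v$ {\em scattered}. In this case $\varphi(v,\cdot)$ takes at least $r/15>323$ values, none of which is an apex. All but at most $23$ of them are of the form $v_i$. Choose $j$ such that at least $100$ of these $v_i$ lie in $V_j$, and let $\psi(v)=o_j$.

Let $e\in E(H_1)$. We choose $\sigma$ on the $16$ remaining rows one at a time. First, for each $v$ which is not scattered, choose an unused $\sigma(v)$ with $\varphi(v,\sigma(v))=\psi(v)$. Next, for each scattered $v$ with $\psi(v)=o_j$, choose an unused $\sigma(v)$ with $\varphi(v,\sigma(v))=v_i\in V_j$, where $i\notin[8]$ and $i$ has cyclic distance more than $2$ from the index of every $v_{i'}$ chosen before. At most $8+15\cdot5+15<100$ values are excluded, so this is possible. Extend $\sigma$ to a bijection.

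If $e$ has no scattered vertex, the edge in (\ref{bij}) is $\psi(e)$. Otherwise it comes from an ordinary edge of $G_n$. Suppose that an edge of $L_0$, $L_1$ or $L_2$ contains $v_i\in V_j$ but none of $v_{i\pm1},v_{i\pm2}$. By the definition of $(A_c,B_c)$, it remains an edge of the same $3$-graph when $v_i$ is replaced by $o_j$. Making this replacement for each scattered vertex shows again that $\psi(e)$ is an edge. Thus $\psi$ is a homomorphism. \q

{\em Proof of Theorem \ref{large}.} By Lemma \ref{Gn}, we can choose $n$ so that $G=G_n^r$ satisfies $r!/r^r<r!\lambda(G)<r!/r^r+c$. For $m>|V(G)|$, let $F_m$ be the product of all connected $r$-graphs on at most $m$ vertices, up to isomorphism, which do not map to $G$. Lemma \ref{mult} gives $F_m\not\to G$, so $\pi(F_m)\ge r!\lambda(G)$.

Suppose that $F_m\not\to H$. Then no factor of $F_m$ maps to $H$. So any $m$ vertices in a blow-up of $H$ span an $r$-graph which maps to $G$, and which therefore has at most $\lambda(G)m^r$ edges. Averaging over $m$-sets and using Proposition \ref{hom}, we get $\pi(F_m)\le\lambda(G)m^r/\binom mr$. This bound tends to $r!\lambda(G)$, so $F_m$ is as required for large $m$. \q

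\section{Preliminaries}\label{prelim}
\subsection{Properties of the Lagrangian function}
\begin{fact}[\cite{FR}]\label{basic}
Let $x$ be an optimum vector for an $r$-graph $G$. Then $\partial\lambda(G,x)/\partial x_v=r\lambda(G)$ whenever $x_v>0$. If $G$ is dense, then all weights are positive and $G$ covers pairs.
\end{fact}

In the rest of this section and in Section \ref{proofs}, $G=(V,E)$ is a dense $3$-graph with optimum vector $x$, and $\rho=6\lambda(G)$. Since $G$ has an edge, $\frac29\le\rho\le1$. For $U\subseteq V$, let $x(U)=\sum_{v\in U}x_v$, and let $x_U$ be the vector which agrees with $x$ on $U$ and is zero elsewhere. The weight of a tuple of vertices is the product of their weights, so $V^k$ has total weight $1$.

We identify each vertex with its unit vector and use the symmetric trilinear form
$$T(f,g,h)=\sum_{(u,v,w):\,uvw\in E}f_ug_vh_w.$$
Then $T(y,y,y)\le\rho$ for every feasible $y$. By Fact \ref{basic},
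\begin{equation}\label{regular}
T(v,x,x)=\rho\qquad\text{for every }v\in V.
\end{equation}
Let $d(u,v)=T(u,v,x)=x(N(u,v))$ be the weighted codegree.

\begin{fact}\label{metric}
The function $\sqrt d$ satisfies the triangle inequality. Moreover, for all $a,u,v\in V$,
$$|d(a,u)-d(a,v)|\le2\sqrt{d(u,v)}.$$
\end{fact}
{\em Proof of Fact \ref{metric}.} Suppose that the entries of $f$ sum to zero. Then $x+\varepsilon f$ is feasible for small $\varepsilon$, and $T(f,x,x)=0$ by (\ref{regular}). Optimality gives $T(f,f,x)\le0$. So $\|f\|=(-T(f,f,x)/2)^{1/2}$ is a seminorm on such vectors, and $\|u-v\|^2=d(u,v)$. This proves the first assertion. The second follows since $d\le1$. \q

\subsection{Preliminaries for the main Lemmas}
Call $B\subseteq V$ a {\em $\delta$-cluster} if $d(u,v)\le\delta$ for all $u,v\in B$. The next lemma is where we use $\rho\ge\frac29$.

\begin{lemma}\label{cluster}
Let $0<\gamma\le10^{-3}$, let $B$ be a $\gamma^2$-cluster, and let $a\in V$. Suppose that the pairs $(p,q)\in(V\setminus B)^2$ with $apq\in E$ have total weight at most $\gamma$. Then $x(B)\ge\frac1{10}$, and for every $b\in B$,
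$$x(B\setminus N(a,b))\le x(N(a,b)\setminus B)+5\gamma.$$
\end{lemma}
{\em Proof of Lemma \ref{cluster}.} An edge with $j$ vertices in $B$ satisfies $j-\binom j2\le1$. Summing over the edges with their weights gives $3T(x_B,x,x)-3T(x_B,x_B,x)\le\rho$. Hence $3\rho\,x(B)-3\gamma^2\le\rho$, and so $x(B)\le(1+\gamma)/3$.

By (\ref{regular}) and the hypothesis,
$$\frac29-\gamma\le2\sum_{p\in B}x_p\,d(a,p).$$
As $d\le1$, this gives $x(B)\ge\frac1{10}$. By Fact \ref{metric}, the right side is at most $2x(B)(d(a,b)+2\gamma)$. Therefore
$$d(a,b)\ge\frac{\frac13-\frac32\gamma}{1+\gamma}-2\gamma\ge\frac13-4\gamma\ge x(B)-5\gamma.$$
Subtracting $x(B\cap N(a,b))$ from both sides completes the proof. \q

The following lemma holds however small the weight of $a$ may be.

\begin{lemma}\label{perturb}
Let $abb'\in E$, and let $U\subseteq V$ have weight $m>0$. If $U\cup\{b,b'\}$ is a $\delta$-cluster with $\delta\le2^{-11}m^2$, then
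$$x(N(a,b)\cap U)+x(N(a,b')\cap U)\ge m/4.$$
\end{lemma}
{\em Proof of Lemma \ref{perturb}.} Suppose not. We move the weight of $U$ onto $b$ and $b'$, and then increase the weight of $a$. Put $y=x_U/m$, $z=(b+b')/2$ and $f=z-y$. The vector $x'=x+mf$ is feasible. Since $y\le x/m$ entrywise,
$$T(f,f,x)\ge-2T(z,y,x)\ge-2\delta,\qquad T(f,f,f)\ge-3T(z,z,y)-T(y,y,y)\ge-\frac{4\delta}m.$$
Together with $T(f,x,x)=0$, these give $T(x',x',x')\ge\rho-10m^2\delta$.

We have $T(a,z,z)=\frac12$, and our supposition says that $2T(a,z,y)<\frac14$. So $T(a,f,f)>\frac14$. Fact \ref{metric} gives $T(a,f,x)\ge-2\sqrt\delta\ge-m/16$. Hence
$$T(a,x',x')=\rho+2mT(a,f,x)+m^2T(a,f,f)\ge\rho+m^2/8.$$
Let $t=m^2/16\le\frac1{16}$ and $x''=(1-t)x'+ta$. As $T(a,a,\cdot)=0$,
\begin{align*}
T(x'',x'',x'')&\ge(1-t)^3(\rho-10m^2\delta)+3t(1-t)^2(\rho+2t)\\
&\ge\rho(1-3t^2)-10m^2\delta+5t^2\\
&\ge\rho+m^4/128-10m^2\delta>\rho.
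\end{align*}
This is impossible because $x''$ is feasible. \q

\begin{lemma}\label{star}
If $U\subseteq V$ and $|U|\ge3$, then there are $b\in U$ and $a\in V$ with $x(N(a,b)\cap U)\ge2^{-16}x(U)^3$.
\end{lemma}
{\em Proof of Lemma \ref{star}.} Put $m=x(U)$ and $\sigma=2^{-16}m^3$, and suppose that no such pair exists. Let $b$ be a lightest vertex of $U$. Then
$$\sum_{v\in U}x_v\,d(b,v)=\sum_{a\in V}x_a\,x(N(a,b)\cap U)<\sigma.$$
So $U'=\{v\in U:d(b,v)\le2\sigma/m\}$ has weight at least $m/2$. It contains $b$, and since $x_b\le m/3$ it contains another vertex $b'$. By Fact \ref{metric}, $U'$ is a $\delta$-cluster with $\delta=8\sigma/m\le2^{-11}x(U')^2$. As $G$ covers pairs, there is an edge $abb'$. By Lemma \ref{perturb}, one of $N(a,b)\cap U'$ and $N(a,b')\cap U'$ has weight at least $m/16>\sigma$, a contradiction. \q

\section{Proofs of the main Lemmas}\label{proofs}
\subsection{$G$ contains no long ladder}
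{\em Proof of Lemma \ref{ladder}.} Suppose that the vertices $a_i,b_i$ form an $\ell$-ladder. For $i<j<k$, each pair in $\{b_i,b_j,b_k\}$ forms an edge with $a_i$ or $a_j$. So by Fact \ref{fromD} it suffices to find $i<j<k$ and vertices $p,q$ such that
\begin{equation}\label{goal}
a_ipq,\ a_jpq\in E,\quad\text{and both $p$ and $q$ see }\{b_i,b_j,b_k\}.
\end{equation}
Assume that this cannot be done.

Let $\gamma=10^{-3}$ and $\delta=\gamma^2/16$. For $i<\ell$ put $B_i=\{v:d(v,b_i)\le\delta\}$. Call $i$ {\em spread} if the pairs $(p,q)\in(V\setminus B_i)^2$ with $a_ipq\in E$ have total weight more than $\gamma$. For such $i$, the set
$$\{(p,q,s,t)\in V^4:\ a_ipq,\ b_ips,\ b_iqt\in E\}$$
has weight more than $\gamma\delta^2$. A tuple lying in three of these sets would give (\ref{goal}). Hence at most $2/(\gamma\delta^2)=5.12\cdot10^{17}$ indices are spread.

Each $B_i$ is a $4\delta$-cluster. If $i$ is not spread, then $x(B_i)\ge\frac1{10}$ by Lemma \ref{cluster}. By averaging, there is a set $I$ of at least $10^{16}$ indices, none of them spread, whose sets $B_i$ have a common vertex. By Fact \ref{metric}, $B=\bigcup_{i\in I}B_i$ is a $16\delta$-cluster. As $16\delta=\gamma^2$, Lemma \ref{cluster} applies to $B$ and each $a_i$ with $i\in I$.

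Call a pair $h<i$ in $I$ {\em bad} if $x(N(a_i,b_h)\setminus B)>\gamma$. Fix $h$. For each bad pair $h<i$, the set
$$\{(q,t)\in V^2:\ a_ib_hq,\ b_iqt\in E\}$$
has weight more than $\gamma\delta$. The vertex $b_h$ sees $\{b_i:i>h\}$, because this set lies in $N(a_h,b_h)$. So a pair $(q,t)$ lying in three of these sets would give (\ref{goal}) with $p=b_h$. Hence there are at most $2/(\gamma\delta)<10^{11}$ bad pairs $h<i$ for each $h$.

We can therefore choose greedily five indices $h<i<j<k<m$ in $I$ with no bad pair among them. By Lemma \ref{cluster}, each of the sets
$$N(a_i,b_h),\quad N(a_j,b_h),\quad N(a_m,b_i),\quad N(a_m,b_j),\quad N(a_m,b_k)$$
misses a part of $B$ of weight at most $6\gamma$. Since $30\gamma<\frac1{10}\le x(B)$, they have a common vertex $q$. Then $\{b_i,b_j,b_k\}\subseteq N(q,a_m)$, so (\ref{goal}) holds with $p=b_h$. This is a contradiction. \q

\subsection{Few vertices carry almost all the weight}
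{\em Proof of Lemma \ref{light}.} Put $m_0=\eta$, $m_i=2^{-16}m_{i-1}^3$ and $\theta(\eta)=m_\ell/2$. Suppose that $U_0=\{v:x_v<\theta(\eta)\}$ has weight at least $\eta$.

Let $i\in[\ell]$, and suppose that $U_{i-1}\subseteq U_0$ has weight at least $m_{i-1}$. Then $|U_{i-1}|\ge3$. Lemma \ref{star} gives $b_i\in U_{i-1}$ and $a_i\in V$ such that $U_i=N(a_i,b_i)\cap U_{i-1}$ has weight at least $m_i$. After $\ell$ steps we have $b_j\in U_i\subseteq N(a_i,b_i)$ for all $i<j$. This is an $\ell$-ladder, a contradiction. \q

\subsection{$G$ has a bounded number of vertices}
{\em Proof of Lemma \ref{bounded}.} By Lemma \ref{ladder}, $G$ has no $\ell$-ladder, so Lemma \ref{light} applies. Define the absolute constants
$$\theta_1=\theta(1/20),\qquad\gamma=\theta_1/1000,\qquad\eta=\gamma^2/4,\qquad M=2^{\lceil1/\theta(\eta)\rceil^2}.$$
By Ramsey's theorem, choose $K$ so that every $M$-coloring of the pairs of a $K$-set has a monochromatic triangle. Put $\kappa_0=1/M$ and $\kappa_i=\kappa_{i-1}^2/(4K)$. We derive a contradiction from
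$$n=|V|\ge\max\{MK,\,2/\kappa_\ell\}.$$

Let $S=\{v:x_v\ge\theta(\eta)\}$. Then $|S|\le1/\theta(\eta)$ and $x(V\setminus S)<\eta$. The {\em trace} of a vertex is the graph which its link induces on $S$. There are at most $M$ traces, so some set $U_0$ of at least $n/M\ge K$ vertices has a common trace $\Gamma$. Let $B\subseteq S$ be the set of isolated vertices of $\Gamma$. Two properties follow.
\begin{itemize}
\item[(a)] Every $q\in S\setminus B$ sees $U_0$, since $U_0\subseteq N(q,t)$ for any edge $qt$ of $\Gamma$.
\item[(b)] If $p\in B$ and $b\in U_0$, then $N(p,b)\cap S=\emptyset$, so $d(p,b)<\eta$. Hence, if $B\ne\emptyset$, the set $B\cup U_0$ is a $\gamma^2$-cluster by Fact \ref{metric}.
\end{itemize}

\begin{claim}\label{blind}
There is $p\in B$ such that $x_p\ge\theta_1$ and $|N(a,p)\cap U_0|<K$ for every $a\in V$.
\end{claim}
{\em Proof of Claim \ref{blind}.} Let $W$ be any $K$-subset of $U_0$. For each pair in $W$ choose a vertex forming an edge with it, and color the pair by the trace of that vertex. We obtain a triple $Y\subseteq W$ whose three pairs form edges with vertices $a_1,a_2,a_3$ of a common trace $\Gamma'$. Since $D\not\to G$, Fact \ref{fromD} shows that
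\begin{equation}\label{nosee}
\text{no edge of $\Gamma'$ has both ends seeing $Y$.}
\end{equation}
By (a), every edge of $\Gamma'$ meets $B$. So each edge of the link of $a_1$ which avoids $B$ has an end outside $S$, and the corresponding ordered pairs have total weight at most $2\eta\le\gamma$. By (b), Lemma \ref{cluster} applies to $B$ and $a_1$. In particular $x(B)\ge\frac1{10}$.

The vertices of weight less than $\theta_1$ have total weight less than $\frac1{20}$, so there is $p\in B$ with $x_p\ge\theta_1$. The set $B$ does not depend on $W$, so we may fix the same $p$ for all $W$. Since $p\notin N(a_1,p)$, Lemma \ref{cluster} gives
$$x(N(a_1,p)\setminus B)\ge x_p-5\gamma>\eta.$$
Thus $N(a_1,p)$ contains a vertex $q\in S\setminus B$. Now $pq$ is an edge of $\Gamma'$, and $q$ sees $Y$ by (a). By (\ref{nosee}), $p$ does not see $Y$, and so it does not see $W$. As $W$ was arbitrary, the claim follows. \q

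We now build a ladder by counting vertices instead of weighing them. Let $b,b'$ be distinct vertices of $U_0$, and choose an edge $abb'$. By (b), $\{p,b,b'\}$ is a $\gamma^2$-cluster, and $\gamma^2\le2^{-11}x_p^2$. Lemma \ref{perturb} with $U=\{p\}$ shows that $p\in N(a,b)\cup N(a,b')$. So, after exchanging the names of $b$ and $b'$ if necessary,
\begin{equation}\label{assign}
b\in N(a,p)\cap U_0\quad\text{and}\quad b'\in N(a,b).
\end{equation}
By Claim \ref{blind}, fewer than $nK$ pairs $(a,b)$ satisfy the first condition in (\ref{assign}).

Let $i\in[\ell]$, and suppose that $U_{i-1}\subseteq U_0$ has at least $\kappa_{i-1}n\ge2$ vertices. Apply (\ref{assign}) to all pairs in $U_{i-1}$. By the pigeonhole principle, there are $a_i\in V$ and $b_i\in U_{i-1}$ such that $U_i=N(a_i,b_i)\cap U_{i-1}$ satisfies
$$|U_i|\ge\frac1{nK}\binom{|U_{i-1}|}2\ge\frac{\kappa_{i-1}^2\,n}{4K}=\kappa_in.$$
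After $\ell$ steps we have an $\ell$-ladder, contrary to Lemma \ref{ladder}. This proves Lemma \ref{bounded}, and with it Theorem \ref{main}. \q

\section{Remark}
The proof gives a computable but very large $n_0$, and it does not identify the elements of $\Pi_1^{(3)}$ between $\frac29$ and $\beta$, if there are any.

\begin{ques}
What is the least element of $\Pi_1^{(3)}$ above $\frac29$? Is $\sqrt3-\frac32$ the least accumulation point of $\Pi_1^{(3)}$?
\end{ques}

We used that only one hypergraph is forbidden in exactly one place, Fact \ref{toD}. A family of density less than $\beta$ has a member which maps to $K_4^-$ and a member which maps to $F_{3,2}$, but these may be different members. The proof of Theorem \ref{main} applies unchanged to every family, finite or infinite, in which some member maps to $D$. If $\frac29$ is not a jump for arbitrary families, then Theorem \ref{main} shows that $\Pi_1^{(3)}$ is not dense in $\Pi_\infty^{(3)}$.

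We have not tried to optimize the bound on $r$ in Theorem \ref{large}.

\begin{ques}
Is $r!/r^r$ a limit from above of elements of $\Pi_1^{(r)}$ for every $r\ge4$?
\end{ques}

\begin{thebibliography}{99}
\bibitem{ADLY} J. Ai, L. Ding, H. Liu and H. Yang, Tree suspensions and transfer functions for single degree Tur\'an spectra, arXiv:2607.06518.
\bibitem{ADFS} N. Alon, I. Dinur, E. Friedgut and B. Sudakov, Graph products, Fourier analysis and spectral techniques, Geom. Funct. Anal. 14 (2004), 913--940.
\bibitem{BT1} R. Baber and J. Talbot, Hypergraphs do jump, Combin. Probab. Comput. 20 (2011), 161--171.
\bibitem{BT2} R. Baber and J. Talbot, New Tur\'an densities for 3-graphs, Electron. J. Combin. 19(2) (2012), P22.
\bibitem{CG} F. Chung and R. Graham, Erd\H{o}s on Graphs: His Legacy of Unsolved Problems, A K Peters, 1998.
\bibitem{CS} D. Conlon and B. Sch\"ulke, Hypergraphs accumulate, Int. Math. Res. Not. (2025), rnae289.
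\bibitem{E64} P. Erd\H{o}s, On extremal problems of graphs and generalized graphs, Israel J. Math. 2 (1964), 183--190.
\bibitem{FR} P. Frankl and V. R\"odl, Hypergraphs do not jump, Combinatorica 4 (1984), 149--159.
\bibitem{GS} B. Gillott and B. Randall Shaw, A note on hypergraph non-jumps, arXiv:2612.05804.
\bibitem{GL} D. Greenwell and L. Lov\'asz, Applications of product colouring, Acta Math. Acad. Sci. Hungar. 25 (1974), 335--340.
\bibitem{Gu} Q. Gu, Counterexamples to Erd\H{o}s Problem 1075, 2026; see \cite[Theorem 3]{GS}.
\bibitem{K} P. Keevash, Hypergraph Tur\'an problems, in: Surveys in Combinatorics 2011, Cambridge University Press, 83--140.
\bibitem{LL1} H. Li and X. Liu, Turing universality, computability, and incompleteness in hypergraph Tur\'an theory, arXiv:2609.04295.
\bibitem{LL2} H. Li and X. Liu, On the structure of uniform Tur\'an densities, arXiv:2610.07049. (Section numbers refer to the version with this title.)
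\bibitem{LM} X. Liu and D. Mubayi, The number $4/9$ is a non-jump for $3$-graphs, arXiv:2605.13567.
\bibitem{XY} Y. Xiao and H. Yang, Prescribed number fields in single degree Tur\'an spectra, arXiv:2611.41011.
\bibitem{YP} Z. Yan and Y. Peng, An irrational Lagrangian density of a single hypergraph, arXiv:2112.14935.
\end{thebibliography}
\end{document}
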